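\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\tv}{{\textsc{tv}}}
\newcommand{\tp}{t^{(+)}_{\textsc{mix}}}
\newcommand{\trel}{t_{\textsc{rel}}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
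\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Adj}{Adj}

\begin{document}
\title{A spectral gap implies cutoff for the Ising model started from all-plus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lubetzky and Sly proved that Glauber dynamics for the Ising model has cutoff on every sequence of graphs of maximum degree $d$ when $\beta<\kappa/d$, for a small absolute constant $\kappa$. The principle of Peres that motivated their theorem predicts more: a spectral gap bounded away from zero should be enough.

We prove this prediction for the dynamics started from all-plus, on arbitrary bounded-degree graphs, with a window of order at most $(\log n)^{2/3}(\log\log n)^{1/3}$. The gap is only assumed at zero field, and the conclusion holds under any bounded external field and any boundary condition. We do not assume uniqueness of the Gibbs measure, spatial mixing or bounded susceptibility, and on nonamenable graphs the result reaches into the phase coexistence regime. For instance, it applies to all trees with $(d-1)\tanh^2\beta<1$, and to all planar graphs up to $\beta$ of order $1/\sqrt d$. The proof traps the dynamics, through censoring inequalities, between two speeds of an auxiliary chain that contracts gradients.
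\end{abstract}
\maketitle

\section{Introduction}

In 2004 Peres proposed that a natural sequence of Markov chains should exhibit cutoff, an abrupt drop of the total-variation distance to equilibrium, whenever its relaxation time is of smaller order than its mixing time. Continuous-time Glauber dynamics for the Ising model on a bounded-degree graph with $n$ vertices needs time at least of order $\log n$ to mix. The principle therefore predicts cutoff, in any geometry, at every temperature at which the spectral gap stays bounded away from zero.

Cutoff was first established on the complete graph~\cite{LLP,DLP}. Lubetzky and Sly then proved it on lattices~\cite{LS1}, eventually at all temperatures above the critical one~\cite{LS4}, and on graphs of sub-exponential growth that satisfy uniform log-Sobolev inequalities~\cite{LS3}. For general graphs, the main theorem of their paper~\cite{LS} gives cutoff when $\beta<\kappa/d$, where $d$ is the maximum degree and $\kappa$ is a small absolute constant. The window is $O(1)$, and the location is the time at which the squared magnetizations sum to~$1$. More recently, Pedrotti and Salez~\cite{PS1,PS2} derived cutoff from curvature, and more generally from a Poincar\'e inequality for the law of the chain out of equilibrium. Together with the available curvature bounds, this gives an $O(1)$-window from every initial state on bounded-degree graphs, again when $\beta$ is small. See also~\cite{SY} for the Potts model on the torus.

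These results on general graphs are perturbative: they need the influence of a spin on its neighbors to be small. A spectral gap is a much weaker requirement. On a ball in the $d$-regular tree, the gap stays bounded away from zero as long as $(d-1)\tanh^2\beta<1$~\cite{BKMP}, whereas uniqueness of the Gibbs measure is lost at $(d-1)\tanh\beta=1$. The former threshold is of order $1/\sqrt d$ and the latter of order $1/d$. Between them, the total influence of one spin on all the others can be a power of $n$, so one cannot expect the clusters of disagreements or of update histories to be subcritical.

Here we show that, for the dynamics started from all-plus, the spectral gap alone implies cutoff on every bounded-degree geometry.

\subsection{Results}
Let $G=(V,E)$ be a graph on $n$ vertices. The Ising measure with couplings $J=(J_e)_{e\in E}$, $J_e\geq0$, and external field $b\in\R^V$ is
\[
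\pi_{J,b}(\sigma)\;\propto\;\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}b_v\sigma_v\Big)\,,\qquad\sigma\in\{\pm1\}^V\,.
\]
Let $\Sigma_{uv}=\pi_{J,0}(\sigma_u\sigma_v)$ be the zero-field correlation matrix, and let $\|\Sigma\|$ be its operator norm on $\ell^2(V)$. Let $\trel$ be the inverse spectral gap of heat-bath dynamics for $\pi_{J,0}$, with each site updated at rate~$1$. The function $\sum_va_v\sigma_v$ has variance $a^{\mathsf T}\Sigma a$ and Dirichlet form at most $\sum_va_v^2$, so
\begin{equation}\label{eq-gap}
\|\Sigma\|\leq\trel\,.
\end{equation}
Write $\tp(\epsilon)$ for the first time at which the dynamics for $\pi_{J,b}$, started from all-plus, is within total-variation distance $\epsilon$ of $\pi_{J,b}$.

\begin{maintheorem}\label{thm-main}
For every $d,K\geq1$ there is a constant $C$ with the following property. Let $G$ be a graph on $n$ vertices with maximum degree at most $d$, and let $0\leq J_e\leq K$ and $|b_v|\leq K$ for all $e$ and $v$. Suppose that $\trel\leq K$, or only that $\|\Sigma\|\leq K$. Then for $0<\epsilon<\frac12$ and $n\geq n_0(d,K,\epsilon)$, both the heat-bath and the Metropolis dynamics for $\pi_{J,b}$ satisfy
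\begin{align*}
\tp(1-\epsilon)&\geq C^{-1}\log n\,,\\
\tp(\epsilon)-\tp(1-\epsilon)&\leq C\epsilon^{-4}(\log n)^{2/3}(\log\log n)^{1/3}\,.
\end{align*}
In particular, along any sequence of bounded-degree graphs and at any $\beta$ for which the zero-field spectral gap is bounded away from zero, the dynamics started from all-plus has cutoff.
\end{maintheorem}

A boundary condition is a bounded field, so all boundary conditions are covered, and reversing the field gives the same result from all-minus. The hypothesis bounds the norm of $\Sigma$ on $\ell^2$. Its norm on $\ell^\infty$, which is the susceptibility $\max_u\sum_v\Sigma_{uv}$, may grow like a power of $n$, as it does in cases \eqref{it-tree} and \eqref{it-rho} below for suitable graphs.

\begin{maincorollary}\label{cor-main}
Fix $d$ and $\beta$, and consider the Ising model with $J\equiv\beta$ on graphs $G_n$ of maximum degree at most $d$ and diverging size, with arbitrary uniformly bounded fields. The dynamics started from all-plus has cutoff in each of the following cases:
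\begin{enumerate}[\rm(i)]
\item\label{it-uniq} $(d-1)\tanh\beta<1$;
\item\label{it-tree} the graphs are forests and $(d-1)\tanh^2\beta<1$;
\item\label{it-rho} $\sup_n\varrho(G_n)\tanh\beta<1$, where $\varrho$ is the largest adjacency eigenvalue.
\end{enumerate}
The last case includes all planar graphs when $\tanh\beta<1/(2\sqrt{5d})$, and all finite subgraphs of the product of the $k$-regular tree with $\Z^m$ when $\tanh\beta<1/(2\sqrt{k-1}+2m)$.
\end{maincorollary}

The wider range of temperatures comes with a weaker conclusion than that of~\cite{LS}. We need bounded degrees, our window diverges, and we do not identify the location of cutoff. Also, the theorem concerns the two extreme initial states. By monotonicity these are the worst ones as far as monotone events are concerned, so it gives cutoff for
\[
\max_{x}\ \max_{\cA\text{ monotone}}\big|\P_x(X_t\in\cA)-\pi_{J,b}(\cA)\big|\,.
\]
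We do not prove that they are asymptotically the worst for all events; see \S\ref{sec:examples}.

The proof does not attempt to show that Glauber dynamics contracts. We construct instead an auxiliary kernel $Q$ that contracts the gradients of increasing functions, and that lies, in the censoring order of Peres and Winkler~\cite{PW} and Fill and Kahn~\cite{FK}, between Glauber dynamics run for two constant times. The evolution under $Q$ is nearly deterministic, and it follows that during a period of length $\ell$ the Glauber dynamics can gain or lose only $O(\ell)$ units of time. These gains and losses are martingale increments, so their total over a period of length $t$ is $O(\sqrt{t\ell})$. This step is in the spirit of Aldous's weak concentration bound for increasing processes~\cite{Aldous}.

To construct $Q$, we raise the couplings from $0$ to $J$ in boundedly many steps, each time representing the increment by auxiliary random fields and running the previous chain in those fields. Decompositions of this type are used to prove functional inequalities in~\cite{BB,BD,CE}. As in~\cite{BD}, we control the effect of the fields by the correlation inequality of Ding, Song and Sun~\cite{DSS}. Censoring was used to compare Glauber dynamics with local block dynamics by Mossel and Sly~\cite{MS}, with a recursive sampler by Chen and Feng~\cite{CF}, and with a chain that has auxiliary variables by Feng and Yang~\cite{FY}. The additional difficulty here is that each level may run for a bounded time only, and so stays far from its equilibrium in total variation. We show that its response to the field nevertheless obeys the equilibrium bound, provided that a Perron-type weight for $\Sigma$ varies by a bounded factor. Cutting the graph along level sets of this weight reduces the general case to that one.

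\subsection*{Organization}
Section~\ref{sec:framework} introduces the censoring order and the auxiliary chains, and states two propositions about them. In \S\ref{sec:cutoff} we deduce Theorem~\ref{thm-main} from these propositions, which are then proved in \S\ref{sec:analysis}. Section~\ref{sec:examples} contains the proof of Corollary~\ref{cor-main} and the questions left open.

\section{Censoring and auxiliary fields}\label{sec:framework}

\subsection{Preliminaries}
Throughout, $G$ and $J$ satisfy the hypotheses of Theorem~\ref{thm-main}. By~\eqref{eq-gap} we may assume that $\|\Sigma\|\leq K$. All constants may depend on $d$ and $K$. Any further dependence is indicated, and no constant depends on the graph. The definitions in this subsection apply to any ferromagnetic Ising measure $\pi$ on $G$.

\subsubsection*{Notation}
We write $\sigma_i$ for the $i$-th coordinate function, $x^i$ for $x$ with the spin at $i$ flipped, and $B(i,r)$ for the closed ball in $G$. Let $\nabla_if(x)$ be the value of $f$ with $x_i$ set to $+1$, minus its value with $x_i$ set to $-1$, and put
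\[
\Lip(f)=\max_x\Big(\sum_i(\nabla_if(x))^2\Big)^{1/2}\,.
\]
Conditional expectation and covariance under $\pi$, given the spins outside $\Lambda\subset V$, are denoted by $E_\Lambda$ and $\Cov_\Lambda$. The inner product of $L^2(\pi)$ is $\langle\cdot,\cdot\rangle$.

The flip rate $c(i,x)$ is $\pi(x^i)/(\pi(x)+\pi(x^i))$ for heat-bath dynamics and $1\wedge\pi(x^i)/\pi(x)$ for Metropolis. The heat-bath semigroup is $H_t=\exp(t\sum_i(E_i-I))$, and $P_t$ denotes whichever of the two semigroups is under study. Both are reversible and preserve increasing functions.

\subsubsection*{The censoring order}
A measure is \emph{increasing} if its density with respect to $\pi$ is an increasing function. The point mass $\delta_+$ at all-plus is an example. An increasing probability measure $\mu$ satisfies
\begin{equation}\label{eq-tv}
\|\mu-\pi\|_\tv=\max\{\mu(\cA)-\pi(\cA):\cA\text{ an increasing event}\}\,.
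\end{equation}
Call a Markov kernel \emph{monotone} if it preserves $\pi$, and both it and its adjoint preserve increasing functions. Such a kernel maps increasing measures to increasing measures. Following~\cite{FK}, for monotone kernels we write
\[
S\preceq S'\quad\text{if}\quad\langle h,Sg\rangle\leq\langle h,S'g\rangle\ \text{ for all increasing }h,g\,.
\]
Thus the smaller kernel is the faster one. Replacing one factor at a time shows that $\preceq$ is preserved under products.

When $h$ and $g$ are increasing, every term of the Dirichlet form $\cE(h,g)=\frac12\sum_{i}\pi(c(i,\cdot)\nabla_ih\nabla_ig)$ is nonnegative. If two monotone reversible semigroups have rates $c\leq c'$, the derivative of $s\mapsto\langle P_sh,P'_{t-s}g\rangle$ is $(\cE'-\cE)(P_sh,P'_{t-s}g)\geq0$, so $P'_t\preceq P_t$. The Metropolis rates lie between the heat-bath rates and twice those rates. Hence
\begin{equation}\label{eq-compare}
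H_{2t}\preceq P_t\preceq H_t\preceq I\,,\qquad\text{and}\qquad P_t\preceq P_s\ \text{ for }s\leq t\,.
\end{equation}

For a monotone kernel $S$, let $\up(S)$ be the least constant such that
\[
\E\big(g(X')-g(X)\big)_+\leq\up(S)\Lip(g)
\]
whenever $g$ is increasing, $X$ has an increasing law, and $X'\sim S(X,\cdot)$. Clearly $\up(SS')\leq\up(S)+\up(S')$. The next lemma uses the forward--backward martingale decomposition of Lyons and Zheng~\cite{LZ}.

\begin{lemma}\label{lem-up}
For every $t\geq0$ we have $\up(P_t)\leq\sqrt t$.
\end{lemma}
\begin{proof}
By continuity we may assume that the initial density is positive. Let $h_s$ be the density of $X_s$, which is increasing, and let $\mathcal L$ be the generator. The time reversal of $(X_s)_{s\leq t}$ is a Markov chain with rates $c(i,x)h_s(x^i)/h_s(x)$. Its generator $\mathcal L'_s$ satisfies
\[
(\mathcal L'_s-\mathcal L)g(x)=\sum_i\frac{c(i,x)}{h_s(x)}\big(h_s(x^i)-h_s(x)\big)\big(g(x^i)-g(x)\big)\geq0\,.
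\]
Consequently $2(g(X_t)-g(X_0))\leq M-M'$, where
\[
M=g(X_t)-g(X_0)-\int_0^t\mathcal Lg(X_s)\,ds\,,\qquad M'=g(X_0)-g(X_t)-\int_0^t\mathcal L'_sg(X_s)\,ds\,.
\]
These are the terminal values of a forward and a backward martingale. The second moment of each is the expected sum of the squared jumps of $g(X_s)$, which is at most $t\Lip(g)^2$ because $c\leq1$.
\end{proof}

\subsection{Lifts and schemes}\label{sec:schemes}
Let $0\leq J'\leq J''\leq J$ be couplings, and put $\delta_e=J''_e-J'_e$. Define $\alpha_e\geq0$ by $\sinh(2\alpha_e)/(2\alpha_e)=e^{2\delta_e}$, with $\alpha_e=0$ if $\delta_e=0$. Then
\begin{equation}\label{eq-alpha}
\alpha_e^2\leq C\delta_e\qquad\text{and}\qquad\frac12\int_{-1}^1e^{\alpha_ez(s+s')}\,dz=e^{\delta_e(1+ss')}\quad\text{for }s,s'\in\{\pm1\}\,.
\end{equation}
For $z\in[-1,1]^E$ let $\zeta_v(z)=\sum_{e\ni v}\alpha_ez_e$, and consider the probability measure on pairs $(\sigma,z)$ with density proportional to
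\begin{equation}\label{eq-joint}
\exp\Big(\sum_{uv\in E}J'_{uv}\sigma_u\sigma_v+\sum_v\big(b_v+\zeta_v(z)\big)\sigma_v\Big)\,.
\end{equation}
This is a bounded form of the Hubbard--Stratonovich transformation. By~\eqref{eq-alpha}, the marginal of $\sigma$ is $\pi_{J'',b}$. Given $z$, the law of $\sigma$ is $\pi_{J',b+\zeta(z)}$. Given $\sigma=x$, the law of $z$ is a product measure $\lambda_x$, whose factor at $e=uv$ has density proportional to $e^{\alpha_ez_e(x_u+x_v)}$.

\begin{definition*}
A \emph{scheme} for given couplings is a family $S=(S_b)_{b\in\R^V}$ of Markov kernels, built by finitely many uses of the following rules.
\begin{enumerate}[(a)]
\item Heat-bath dynamics for the product measure $\pi_{0,b}$, run for time $1$, is a scheme of length $1$ for the zero couplings.
\item The product of two schemes for the same couplings is a scheme for those couplings, and lengths add.
\item If $S$ is a scheme of length $\tau$ for $J'$, then its \emph{lift}
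\[
\hat S_b(x,\cdot)=\int S_{b+\zeta(z)}(x,\cdot)\,\lambda_x(dz)
\]
is a scheme of length $\tau+1$ for $J''$.
\end{enumerate}
\end{definition*}

We usually omit the subscript $b$. A run of a scheme of length $\tau$ consists of $\tau$ rounds. Each round draws, independently given the past, either one variable $z_e$ for every edge or one new spin for every vertex. We generate each variable as the quantile of its own independent uniform \emph{seed}. For fixed seeds, all the variables are increasing functions of the initial state and of $b$.

Conditioning on $z$ under~\eqref{eq-joint} gives
\begin{equation}\label{eq-lift}
\langle h,\hat S_bg\rangle_{\pi_{J'',b}}=\E_z\,\langle h,S_{b+\zeta(z)}g\rangle_{\pi_{J',b+\zeta(z)}}\,.
\end{equation}
By induction, a scheme for $J'$ preserves $\pi_{J',b}$, and its adjoint is a scheme of the same length. In particular it is monotone. Powers and lifts of reversible schemes are reversible.

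\begin{lemma}\label{lem-censor}
Let $S$ be a scheme of length $\tau$ for $J'$. Then, with respect to $\pi_{J',b}$,
\[
H_\tau\preceq S_b\preceq I\qquad\text{and}\qquad\up(S_b)\leq\tau\,.
\]
\end{lemma}
\begin{proof}
Rule (a) is covered by~\eqref{eq-compare} and Lemma~\ref{lem-up}, and the assertions are preserved by rule~(b). Suppose they hold for $S$, and consider its lift. The inequality $\hat S\preceq I$ follows from~\eqref{eq-lift}. If $X$ has law $h\,\pi_{J'',b}$ and $z\sim\lambda_X$, then the law of $X$ given $z$ is proportional to $h\,\pi_{J',b+\zeta(z)}$. So conditioning on $z$ also gives $\up(\hat S)\leq\tau$.

For the remaining inequality, let $H_t$ and $E_i$ refer to $\pi_{J'',b}$. Let $\tilde H_t$ and $\tilde E_i$ refer to $\pi_{J',b+\zeta(z)}$, acting on functions of $(\sigma,z)$ with $z$ held fixed. Take inner products under~\eqref{eq-joint}. For increasing $h$ and $g$, the induction hypothesis and~\eqref{eq-lift} give $\langle h,\hat Sg\rangle\geq\langle\tilde H_\tau h,g\rangle$. Put $h_s=\tilde H_sh$ and $g_s=H_{\tau-s}g$. Since $E_ig_s$ does not depend on $\sigma_i$,
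\[
\frac d{ds}\langle h_s,g_s\rangle=\sum_i\big(\langle\tilde E_ih_s,g_s\rangle-\langle h_s,E_ig_s\rangle\big)=\sum_i\langle\tilde E_ih_s,g_s-E_ig_s\rangle=\sum_i\pi_{J'',b}\big(\Cov_i(f_i,g_s)\big)\,,
\]
where $f_i(x)=\int\tilde E_ih_s(x,z)\,\lambda_x(dz)$. The function $\tilde E_ih_s$ is increasing in $(x,z)$, and $\lambda_x$ is stochastically increasing in $x$. Hence $f_i$ is increasing and each covariance is nonnegative. It follows that $\langle\tilde H_\tau h,g\rangle\geq\langle h,H_\tau g\rangle$.
\end{proof}

The two results below are proved in \S\ref{sec:analysis}. The first is the main construction. The second is derived from it, and is all that the proof of cutoff uses.

\begin{proposition}\label{prop-R}
There is a scheme $R$ for $J$, of length bounded in terms of $d$ and $K$, such that $\Lip(R_bg)\leq\frac12\Lip(g)$ for every increasing $g$ and every $b$ with $\|b\|_\infty\leq K$.
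\end{proposition}

\begin{proposition}\label{prop-Q}
There is an integer $\tau=\tau(d,K)$ such that, for $\pi=\pi_{J,b}$ with $\|b\|_\infty\leq K$, some monotone kernel $Q$ has the following properties for all increasing $g$.
\begin{enumerate}[\rm(Q1)]
\item $P_\tau\preceq Q\preceq P_{1/\tau}$ and $\up(Q)\leq\tau$.
\item $\Lip(Qg)\leq\frac12\Lip(g)$ and $\Lip(Qg)\leq\tau\|g\|_\infty$.
\item The variance of $g$ is at most $\tau\Lip(g)^2$ under $Q^k(x,\cdot)$, for all $k$ and $x$, and also under $\pi$.
\end{enumerate}
\end{proposition}

\section{Cutoff from the all-plus state}\label{sec:cutoff}
In this section we prove Theorem~\ref{thm-main} modulo Proposition~\ref{prop-Q}. Here $\pi=\pi_{J,b}$, and $Q$ and $\tau$ are as in that proposition.

\subsection{The order of the mixing time}
\begin{claim}\label{clm-order}
For fixed $0<\epsilon<\frac12$ and large $n$, we have $C^{-1}\log n\leq\tp(1-\epsilon)\leq C\log n$.
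\end{claim}
\begin{proof}
For an increasing event $\cA$, (Q1) and (Q2) give
\[
\delta_+P_{\tau k}(\cA)-\pi(\cA)\leq\delta_+Q^k(\cA)-\pi(\cA)\leq n\Lip(Q^k\one_\cA)\leq2\tau n2^{-k}\,.
\]
With~\eqref{eq-tv}, this proves the upper bound.

By~\eqref{eq-tv} and~\eqref{eq-compare}, it suffices to prove the lower bound for heat-bath dynamics. Let $f=\sum_i\sigma_i$. In the monotone coupling of the chain from all-plus with a stationary copy, a site disagrees at time $t$ if it did so initially and has not been updated. So $\delta_+H_t(f)-\pi(f)\geq cne^{-t}$. In the same coupling the expected number of disagreements grows at exponential rate at most $d$, so $|\nabla_iH_sf|\leq2e^{ds}$. The quadratic variation of the martingale $H_{t-s}f(X_s)$ gives the general bound
\begin{equation}\label{eq-var}
\var_{H_t(x,\cdot)}(f)\leq\int_0^t\Lip(H_sf)^2\,ds\,,
\end{equation}
which here is at most $4nte^{2dt}$. Also $\var_\pi(f)\leq4\tau n$ by (Q3). At time $t=\log n/(4d+4)$ both variances are $o(n^2e^{-2t})$, so the total-variation distance tends to $1$ by Chebyshev's inequality.
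\end{proof}

\subsection{The window}
Let $1\leq q\leq\ell$ be integers, to be chosen later. We interrupt the dynamics every $\ell$ units of time by $q$ steps of $Q$. Set
\[
F=Q^qP_\ell\,,\qquad D=Q^{2\tau^2\ell}\,,\qquad r=2\tau^3\,,\qquad\eta=2\tau2^{-q}\,,\qquad\omega=2\tau\ell\eta\,.
\]
By (Q1) and the inequality $\ell+\tau q\leq2\tau\ell$,
\begin{equation}\label{eq-sandwich}
P_{\ell+\tau q}\preceq F\preceq P_\ell\qquad\text{and}\qquad F^r\preceq P_{r\ell}\preceq D\preceq P_{2\tau\ell}\preceq F\,.
\end{equation}
The following lemma turns these comparisons of laws into bounds along a trajectory: up to a small error, $Dg(X)\leq g(X')\leq g(X)$.

\begin{lemma}\label{lem-step}
Let $X$ have an increasing law $\mu$, let $X'\sim F(X,\cdot)$, and let $g$ be increasing with $\Lip(g)\leq\eta$. Then
\[
\E\big(g(X')-g(X)\big)_+\leq\omega\qquad\text{and}\qquad\E\big(Dg(X)-g(X')\big)_+\leq\omega\,.
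\]
\end{lemma}
\begin{proof}
The first bound holds since $\up(F)\leq\tau q+\sqrt\ell\leq2\tau\ell$. For the second, let $X''\sim D(X,\cdot)$. For every $a\in\R$, the restriction of $\mu$ to $\{Dg>a\}$ is an increasing measure, and $(a-g)_+$ is a decreasing function. As $D\preceq F$,
\[
\E\big[\one_{\{Dg(X)>a\}}(a-g(X'))_+\big]\leq\E\big[\one_{\{Dg(X)>a\}}(a-g(X''))_+\big]\,.
\]
Integrating over $a$, and then applying (Q3) conditionally on $X$, gives
\[
\E\big(Dg(X)-g(X')\big)_+^2\leq\E\big(Dg(X)-g(X'')\big)_+^2\leq\tau\eta^2\leq\omega^2\,.\qedhere
\]
\end{proof}

Fix an increasing event $\cA$. Let $(Z_j)$ be the chain with kernel $F$ started from all-plus, and put
\[
g_k=F^k\one_\cA\,,\qquad p_k=\P(Z_k\in\cA)\,.
\]
Each $Z_j$ has an increasing law, and $p_k$ is nonincreasing because $F\preceq I$. Each $g_k$ is increasing with values in $[0,1]$, and (Q2) gives $\Lip(g_k)\leq\eta$ for $k\geq1$. We next show that $g_1(Z_N)$ is concentrated unless $(p_k)$ drops noticeably just after step $N$.

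\begin{lemma}\label{lem-mart}
Let $N\geq1$ and $\vartheta=\sqrt N\,(p_N-p_{N+r}+2\omega)$. Then
\[
\E\,|g_1(Z_N)-p_{N+1}|\leq\sqrt{\vartheta+2N\omega}+\vartheta\,.
\]
\end{lemma}
\begin{proof}
The martingale $M_j=g_{N+1-j}(Z_j)$ runs from $M_0=p_{N+1}$ to $M_N=g_1(Z_N)$. For $0\leq j<N$ define
\[
\xi_j=M_{j+1}-M_j\,,\qquad U_j=g_{N-j}(Z_j)-M_j\,,\qquad W_j=M_j-Dg_{N-j}(Z_j)\,.
\]
Note that $(U_j)$ is also a martingale. With $g=g_{N-j}$ we have
\[
U_j-\xi_j=g(Z_j)-g(Z_{j+1})\,,\qquad W_j+\xi_j=g(Z_{j+1})-Dg(Z_j)\,.
\]
Both variables lie in $[-1,1]$, and by Lemma~\ref{lem-step} the negative part of each has mean at most $\omega$. Therefore the negative part of their product has mean at most $2\omega$. By Jensen's inequality given $Z_j$, the negative parts of $U_j$ and $W_j$ have mean at most $\omega$ as well. Moreover $\E U_j=p_N-p_{N+1}$, and $\E W_j\leq p_{N+1}-p_{N+r}$ because $F^r\preceq D$. Thus
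\[
\E|U_j|\leq\vartheta/\sqrt N\qquad\text{and}\qquad\E|W_j|\leq\vartheta/\sqrt N\,.
\]
Let $\varsigma$ be the first $j<N$ with $|U_j|>1/\sqrt N$, and let $\varsigma=N$ if there is none. By Doob's maximal inequality, $\P(\varsigma<N)\leq\vartheta$. In the identity
\[
\xi_j^2=U_jW_j+\xi_j(U_j-W_j)-(U_j-\xi_j)(W_j+\xi_j)\,,
\]
the middle term has mean zero given $Z_0,\ldots,Z_j$. Hence
\[
\E\big[\xi_j^2\one_{\{\varsigma>j\}}\big]\leq\E|W_j|/\sqrt N+2\omega\leq\vartheta/N+2\omega\,.
\]
Summing over $j$ gives $\E(M_\varsigma-M_0)^2\leq\vartheta+2N\omega$. Finally, $|M_N-M_\varsigma|\leq\one_{\{\varsigma<N\}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $t=\tp(1-\epsilon)$, which is of order $\log n$ by Claim~\ref{clm-order}. Choose
\[
q=\lceil2\log_2t\rceil\,,\qquad\ell=\lceil t^{1/3}q^{2/3}\rceil\,,\qquad N_0=\lceil t/\ell\rceil\,,\qquad k=\lceil32\epsilon^{-4}\sqrt{N_0}\,\rceil\,,\qquad N_1=N_0+kr\,.
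\]
For large $n$ we have $q\leq\ell$ and $N_1\leq2N_0$, and $N_1\omega=O(1/t)$. All error terms below are uniform in the event $\cA$.

Since $(p_j)$ is nonincreasing and lies in $[0,1]$, one of the $k$ values $N=N_0+ir$, $0\leq i<k$, satisfies $p_N-p_{N+r}\leq1/k$. For this $N$ we have $\vartheta\leq\epsilon^4/16+o(1)$, and Lemma~\ref{lem-mart} gives
\[
\E\,|g_1(Z_N)-p_{N+1}|\leq\epsilon^2/2
\]
for large $n$. By (Q3), also $\pi(|g_1-\pi(\cA)|)\leq\sqrt\tau\,\eta\leq\epsilon^2/2$.

Now $F^N\preceq P_t$ by~\eqref{eq-sandwich}, so~\eqref{eq-tv} shows that the law of $Z_N$ is within distance $1-\epsilon$ of $\pi$. As in~\cite{PS2}, consider the pointwise minimum of these two measures, whose mass is at least $\epsilon$. Integrating the triangle inequality against it yields
\[
\epsilon\,|p_{N+1}-\pi(\cA)|\leq\E\,|g_1(Z_N)-p_{N+1}|+\pi\big(|g_1-\pi(\cA)|\big)\leq\epsilon^2\,.
\]
Let $s=N_1(\ell+\tau q)$, which does not depend on $\cA$. By~\eqref{eq-sandwich} again,
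\[
\delta_+P_s(\cA)\leq p_{N_1}\leq p_{N+1}\leq\pi(\cA)+\epsilon\,.
\]
This holds for every increasing $\cA$, so $\tp(\epsilon)\leq s$. It remains to note that
\[
s-t\leq\ell+kr\ell+2N_0\tau q\leq C\big(\epsilon^{-4}\sqrt{t\ell}+tq/\ell\big)\leq C'\epsilon^{-4}t^{2/3}(\log t)^{1/3}\,.\qedhere
\]
\end{proof}

\section{Analysis of the schemes}\label{sec:analysis}

\subsection{Local estimates: Proof of Proposition~\ref{prop-Q} modulo Proposition~\ref{prop-R}}
We begin with crude bounds that hold for every scheme. The derivative $\partial_{b_i}$ always acts on the kernel, with the function held fixed.

\begin{lemma}\label{lem-local}
Let $S$ be a scheme of length at most $\tau$, and let $\|b\|_\infty\leq B$. There is $C=C(\tau,B)$ such that the following hold for all $i,x,y$ and all functions $f$, with $\Lambda=B(i,2\tau)$.
\begin{enumerate}[\rm(a)]
\item Each of $S(x^i,y)$, $S(x,y^i)$ and $|\partial_{b_i}S(x,y)|$ is at most $CS(x,y)$.
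\item Each of $|\nabla_iSf(x)|$, $|\partial_{b_i}Sf(x)|$ and $|\Cov_{S(x,\cdot)}(\sigma_i,f)|$ is at most $C\sum_{k\in\Lambda}S|\nabla_kf|(x)$.
\item $\Lip(Sf)\leq C\|f\|_\infty$ and $\var_{S(x,\cdot)}(f)\leq C\Lip(f)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The fields met during a run are bounded in terms of $\tau$ and $B$. So the joint density of all the variables drawn is a product of one factor for each variable, and each factor is bounded above and below and has bounded derivatives in $b$. Only boundedly many factors involve $x_i$, $b_i$ or the final spin $y_i$. This proves (a).

A variable drawn at a vertex $v$, or at an edge containing $v$, is a function of the initial spins, the fields and the seeds in $B(v,\tau)$. Let $f_\Lambda$ be $f$ with all spins in $\Lambda$ set to $+1$. Then the three quantities in (b) vanish for $f_\Lambda$. For $f-f_\Lambda$ they are at most $CS|f-f_\Lambda|(x)$, by (a). Changing the spins in $\Lambda$ one at a time, and using (a) again, we get
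\begin{equation}\label{eq-osc}
S|f-f_\Lambda|^p\leq C\sum_{k\in\Lambda}S|\nabla_kf|^p\qquad(p=1,2)\,.
\end{equation}
This proves (b).

For (c), write $Sf(x^i)-Sf(x)=\E[\chi_if(Y)]$, where $Y$ is the output of a run from $x$, and $1+\chi_i$ is the ratio of the joint densities of the runs from $x^i$ and from $x$. The variables $\chi_i$ are bounded and centered, and $\chi_i$ and $\chi_k$ are independent when $\dist(i,k)>2\tau$. Thus $\E(\sum_ia_i\chi_i)^2\leq C\sum_ia_i^2$ for all real $a_i$, which gives the first bound by duality. Resampling a seed at $i$, or at an edge containing $i$, changes $Y$ only inside $\Lambda$. The second bound therefore follows from the Efron--Stein inequality and~\eqref{eq-osc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-Q}]
Let $R$ be given by Proposition~\ref{prop-R}, and let $\tau_0$ bound its length. We first show that for some constant $0<t_0\leq1$,
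\begin{equation}\label{eq-short}
\Lip(H_tRf)\leq C\Lip(f)\qquad\text{for all $f$ and all }t\leq t_0\,.
\end{equation}
Run heat-bath dynamics from $x$ and from $x^i$ with the same updates, and let $X_t$ be the former chain. The two chains agree outside $\cC_i$, the component of $i$ in the set consisting of $i$ and the sites updated by time $t$. Counting connected sets gives $\P(|\cC_i|\geq m)\leq(ed)^mt^{m-1}$. Changing the spins of $\cC_i$ one at a time and using Lemma~\ref{lem-local}(a,b), we obtain
\[
|\nabla_iH_tRf(x)|\leq\sum_k\E\Big[C^{|\cC_i|}\one_{\{\dist(i,k)\leq|\cC_i|+2\tau_0\}}\,R|\nabla_kf|(X_t)\Big]\,.
\]
If $t_0$ is small enough, the Cauchy--Schwarz inequality bounds this by
\[
C'\sum_k(2d)^{-\dist(i,k)}\big(H_tR(\nabla_kf)^2(x)\big)^{1/2}\,.
\]
The matrix $(2d)^{-\dist(i,k)}$ is symmetric with row sums at most $2$, and~\eqref{eq-short} follows.

Set $Q=R^mH_{t_0}R$, with a constant $m\geq1$ for which $2^{-m}C\leq\frac12$, where $C$ is the constant in~\eqref{eq-short}. Then (Q2) follows from Proposition~\ref{prop-R}, \eqref{eq-short} and Lemma~\ref{lem-local}(c). By Lemma~\ref{lem-censor}, $H_{(m+1)\tau_0+1}\preceq Q\preceq H_{t_0}$. Together with~\eqref{eq-compare} and the bounds on $\up$ in Lemmas~\ref{lem-up} and~\ref{lem-censor}, this gives (Q1) for large $\tau$.

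For (Q3) we use the inequality
\[
\var_{SS'(x,\cdot)}(g)\leq\var_{S(x,\cdot)}(S'g)+\max_y\var_{S'(y,\cdot)}(g)\,,
\]
valid for any two kernels. Apply it to the factors of $Q$, using Lemma~\ref{lem-local}(c) for $R$, and \eqref{eq-var} and~\eqref{eq-short} for $H_{t_0}$. This gives $\var_{Q(x,\cdot)}(g)\leq C\Lip(g)^2$ for increasing $g$. Applied to $Q^k$, it then bounds the variance by $C\sum_{j\geq0}4^{-j}\Lip(g)^2$. The kernel $Q$ has positive entries, so $Q^k(x,\cdot)\to\pi$ and the same bound holds under~$\pi$.
\end{proof}

\subsection{Weights and the equilibrium response}
Let $\Adj$ be the adjacency matrix of $G$, let $\bar K=K+d+1$, and define the positive vector
\[
w=\sum_{m\geq0}\bar K^{-m}(\Sigma+\Adj)^m\one\,,\qquad\text{so that}\qquad(\Sigma+\Adj)w\leq\bar Kw\,.
\]
The series converges because $\|\Sigma\|\leq K$. This is our only use of that hypothesis.

For a matrix $A$ with nonnegative entries, let $\|A\|_w$ be the least $c$ such that $Aw\leq cw$ and $A^{\mathsf T}w\leq cw$. This quantity is subadditive, submultiplicative and increasing in the entries. By Schur's test it dominates the operator norm on $\ell^2$. The matrix $I_r=(\one_{\{\dist(i,k)\leq r\}})_{i,k}$ is entrywise at most $(\Sigma+\Adj)^r$, so $\|I_r\|_w\leq\bar K^r$.

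Besides the FKG and Griffiths inequalities, we need the following case of~\cite[Theorem~1.1]{DSS}. In a ferromagnetic Ising model on a finite graph with an arbitrary external field,
\begin{equation}\label{eq-dss}
\E[\sigma_i\mid\sigma_k=1]-\E[\sigma_i\mid\sigma_k=-1]\leq2\,\E_0[\sigma_i\sigma_k]\,,
\end{equation}
where $\E_0$ refers to the same model with zero field. The iteration in the next proof is modeled on that of Simon~\cite{Simon}.

\begin{lemma}\label{lem-static}
There is a nonnegative matrix $\Theta$ such that, for all couplings $0\leq J'\leq J$, all fields $b\in\R^V$, all $i\in\Lambda\subset V$ and all increasing $g$, the measure $\pi_{J',b}$ satisfies
\[
\Cov_\Lambda(\sigma_i,g)\leq\sum_{k\in\Lambda}\Theta_{ik}\,E_\Lambda\nabla_kg\,.
\]
Moreover $\|(\Theta_{ik}\one_{\{\dist(i,k)\geq r\}})_{i,k}\|_w\leq Ce^{-cr}$ for all $r\geq0$, with $C,c>0$ depending only on $d$ and $K$.
\end{lemma}
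\begin{proof}
Fix the spins outside $\Lambda$. For $k\in\Lambda$ put $a_k=\Cov_\Lambda(\sigma_k,g)\geq0$ and $v_k=E_\Lambda\nabla_kg$, and extend both vectors by zero. Let $r_0=\lceil2\bar K\rceil$, take $1\leq r\leq r_0$, and let $\Lambda'=\Lambda\cap B(i,r-1)$. Then
\[
a_i=E_\Lambda\Cov_{\Lambda'}(\sigma_i,g)+\Cov_\Lambda(E_{\Lambda'}\sigma_i,g)\,.
\]
The covariance $\Cov_{\Lambda'}(\sigma_i,g)$ is at most the expected absolute difference between the values of $g$ at two independent samples from the conditional measure on $\Lambda'$. For a product measure, exchanging one coordinate at a time bounds this by the sum of the means of $\nabla_kg$ over $k\in\Lambda'$. Whatever the fields, the conditional measure is within a constant factor of the product measure obtained by deleting the edges inside $\Lambda'$. Hence the first term is at most $C(I_{r_0}v)_i$.

As a function of the spins in $\Lambda$, the expectation $E_{\Lambda'}\sigma_i$ depends only on the sites $k$ with $\dist(i,k)=r$. By~\eqref{eq-dss} and the Griffiths inequality, $\nabla_kE_{\Lambda'}\sigma_i\leq2\Sigma_{ik}$. So $\sum_{k:\dist(i,k)=r}\Sigma_{ik}\sigma_k-E_{\Lambda'}\sigma_i$ is increasing in the spins of $\Lambda$, and by FKG the second term is at most $\sum_{k:\dist(i,k)=r}\Sigma_{ik}a_k$.

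Averaging over $r$ gives $a\leq CI_{r_0}v+\Sigma'a$, where $\Sigma'_{ik}=r_0^{-1}\Sigma_{ik}\one_{\{\dist(i,k)\leq r_0\}}$ satisfies $\|\Sigma'\|_w\leq\frac12$. We may thus take $\Theta=C\sum_{m\geq0}(\Sigma')^mI_{r_0}$. The $m$-th term has norm $O(2^{-m})$ and vanishes beyond distance $(m+1)r_0$, which gives the last assertion.
\end{proof}

\subsection{The response of a contracting scheme}
Let $A$ be a nonnegative matrix. We say that a scheme $S$ has \emph{gradient matrix} $A$, for fields up to $B$, if
\begin{equation}\label{eq-matrix}
\nabla_iSg(x)\leq\sum_kA_{ik}\big(S(\nabla_kg)^2(x)\big)^{1/2}
\end{equation}
for all $i$ and $x$, all increasing $g$ and all $\|b\|_\infty\leq B$. It has \emph{response matrix} $A$ if the same holds with $\partial_{b_i}Sg(x)$ on the left. Both left-hand sides are nonnegative. If $S$ and $S'$ have gradient matrices $A$ and $A'$, then $SS'$ has gradient matrix $AA'$, by Minkowski's inequality.

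Call couplings $0\leq J'\leq J$ \emph{$L$-flat} if $w_u\leq Lw_v$ whenever $u$ and $v$ lie in the same component of the graph $(V,\{e:J'_e>0\})$.

The next lemma is the central step. A crude bound on the response of a scheme would deteriorate with its length, and could not be iterated. The lemma shows that a high power of a contracting scheme has nearly the equilibrium response matrix $\Theta$, whatever the length of that scheme.

\begin{lemma}\label{lem-response}
Let $J'$ be $L$-flat. Let $T$ be a reversible scheme for $J'$, of length at most $\tau$, which has a gradient matrix $A$ with $\|A\|_w\leq\frac12$ for fields up to $B$. For every $\eta>0$ there is $m=m(\tau,B,L,\eta)$ such that, for fields up to $B$, the scheme $T^m$ has a gradient matrix $A'$ and a response matrix $\Theta+A'$ with $\|A'\|_w\leq\eta$.
\end{lemma}

In the rest of this subsection $\pi=\pi_{J',b}$ with $\|b\|_\infty\leq B$, and constants may depend on $\tau$, $B$ and $L$. Fix $x$, and let $h_m$ be the density of $T^m(x,\cdot)$ with respect to $\pi$. We first show that, when $m$ is large, each spin is close to equilibrium conditionally on all the others.

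\begin{claim}\label{clm-local}
There are $\epsilon_m\downarrow0$, depending only on $d,K,\tau,B,L$, such that $\pi(|\nabla_jh_m|)\leq\epsilon_m$ for all $j$ and $x$.
\end{claim}
\begin{proof}
By~\eqref{eq-matrix} we have $\nabla_iT^s\sigma_k\leq2(A^s)_{ik}$. A scheme for $J'$ acts separately on the components of $J'$, so the left side vanishes unless $i$ and $k$ lie in the same component. By flatness, the row and column sums of the matrix $\frac12\|\nabla_iT^s\sigma_k\|_\infty$ are therefore at most $L2^{-s}$. Runs of $T^s$ with common seeds are monotonically coupled, so this has two consequences for such runs:
\begin{enumerate}[(1)]
\item from states that differ at one site, the outputs differ with probability at most $L2^{-s}$;
\item from arbitrary states, the outputs differ at any given site with probability at most $L2^{-s}$.
\end{enumerate}

Take $s<m$. Let $Y_0\sim\pi$, and obtain $Y'_0$ from $Y_0$ by a heat-bath update at $j$. Run $T^s$ from both states with common seeds, and call the outputs $Y$ and $Y'$. The pair $(Y,Y')$ is exchangeable, and $Y\sim\pi$. By reversibility $h_m=T^sh_{m-s}$. The update at $j$ flips the spin with probability bounded below, so
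\begin{equation}\label{eq-phi}
c\,\pi(|\nabla_jh_m|)\leq\E|h_m(Y_0)-h_m(Y_0')|\leq2\,\E\big[h_{m-s}(Y)\one_{\{Y\neq Y'\}}\big]=2\,T^{m-s}\varphi(x)\,,
\end{equation}
where $\varphi(y)=\P(Y\neq Y'\mid Y=y)$. By (1), $\pi(\varphi)\leq L2^{-s}$.

We claim that $\varphi$ depends only on the spins within distance $O(s\tau)$ of $j$. The \emph{history} of a run consists of its successive spin configurations, including the initial one, and the vector $z$ drawn at each lift. Given the history of the run from $Y_0$, the seeds are independent, and the law of each is determined by the history at distance at most $1$ from it. The event $\{Y\neq Y'\}$ is determined by $Y_0$, $Y_0'$ and the seeds in $B(j,2s\tau)$. Its conditional probability given the history is thus a function of the history within distance $O(s\tau)$ of $j$.

Next, for any scheme started from its Ising measure and conditioned to end at $y$, the history read backward is distributed as the history of the adjoint scheme started from $y$. This follows by induction on the rules of \S\ref{sec:schemes}. For rule (a) it is reversibility, and for rule (b) it is the Markov property. For rule (c), the inner run is stationary given $z$. So the final state and $z$ have the joint law~\eqref{eq-joint}, the law of $z$ given the final state $y$ is $\lambda_y$, and the induction hypothesis applies given~$z$. In a run of length at most $s\tau$ from $y$, the history in a ball depends on $y$ only within distance $s\tau$ of that ball. This proves the claim about $\varphi$.

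By (2), it follows that $T^{m-s}\varphi(x)\leq\pi(\varphi)+C_s2^{-(m-s)}$. Insert this in~\eqref{eq-phi}, and let first $m$ and then $s$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-response}]
Take $1\leq s<m$, and write
\[
U=T^s\,,\qquad h=h_{m-s}\,,\qquad\rho=T^m(x,\cdot)=(Uh)\pi\,,\qquad v_k=\|\nabla_kg\|_{L^2(\rho)}\,.
\]
By the product rule,
\begin{equation}\label{eq-split}
\partial_{b_i}T^mg(x)=\sum_{r=s}^{m-1}T^{m-1-r}(\partial_{b_i}T)T^rg(x)+\xi(g)\,,
\end{equation}
where $\xi$ is the signed measure $\xi(y)=\sum_{y'}h(y')\pi(y')\,\partial_{b_i}U(y',y)$. By Lemma~\ref{lem-local}(b), the gradient matrix $A^r$ of $T^r$, and Jensen's inequality, the sum over $r$ is at most $C\sum_{r\geq s}(I_{2\tau}A^rv)_i$.

To estimate $\xi(g)$, let $\Lambda=B(i,2s\tau)$. Call a signed measure $\xi'$ \emph{negligible} if $|\xi'|\leq C_s\rho$ pointwise and the total mass of $|\xi'|$ is at most $C_s\epsilon_{m-s}$. By the Cauchy--Schwarz inequality, such a measure satisfies
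\begin{equation}\label{eq-negl}
|\xi'(f)|\leq C_s\sqrt{\epsilon_{m-s}}\;\|f\|_{L^2(\rho)}\qquad\text{for every }f\,.
\end{equation}
We use two negligible measures.

The first is $\rho E_\Lambda-\rho$, whose density with respect to $\pi$ is $E_\Lambda h_m-h_m$. Flipping a spin changes both $\pi$ and $\rho$ by a bounded factor; for $\rho$, apply Lemma~\ref{lem-local}(a) to the last factor $T$. This gives the pointwise bound. The total mass is at most $C_s\sum_{k\in\Lambda}\pi(|\nabla_kh_m|)$, and Claim~\ref{clm-local} applies.

The second is $\xi-\psi\rho$, where $\psi=\sigma_i-U\sigma_i$. The pointwise bound follows from Lemma~\ref{lem-local}(a) for~$U$. Differentiating the identity $U(y',y)=\pi(y)U(y,y')/\pi(y')$ in $b_i$ gives
\[
\xi/\pi=\sigma_i\,Uh-U(\sigma_ih)+(\partial_{b_i}U)h\,.
\]
So the density of $\xi-\psi\rho$ at $y$ is $(\partial_{b_i}U)h(y)-\Cov_{U(y,\cdot)}(\sigma_i,h)$. By Lemma~\ref{lem-local}(b) and the invariance of $\pi$, the total mass is at most $C_s\sum_{k\in\Lambda}\pi(|\nabla_kh|)$, and Claim~\ref{clm-local} applies again.

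Now let $f=g-E_\Lambda g$. Changing the spins of $\Lambda$ one at a time gives $\|f\|_{L^2(\rho)}\leq C_s\sum_{k\in\Lambda}v_k$. The function $E_\Lambda g$ does not depend on the spins in $\Lambda$, so $\xi(E_\Lambda g)=0$ by Lemma~\ref{lem-local}(b). Write $\approx$ for equality up to an error of at most $C_s\sqrt{\epsilon_{m-s}}\sum_{k\in\Lambda}v_k$. Two uses of~\eqref{eq-negl} give
\[
\xi(g)=\xi(f)\approx\rho(\psi f)\approx\rho\big(E_\Lambda(\psi f)\big)=\rho\big(\Cov_\Lambda(\psi,g)\big)\,.
\]
Since $U\sigma_i$ is increasing, FKG gives $\Cov_\Lambda(\psi,g)\leq\Cov_\Lambda(\sigma_i,g)$. The entries of $\Theta$ are bounded by its operator norm, so Lemma~\ref{lem-static} and one more use of~\eqref{eq-negl} give
\[
\rho\big(\Cov_\Lambda(\psi,g)\big)\leq\sum_{k\in\Lambda}\Theta_{ik}\,\rho(E_\Lambda\nabla_kg)\approx\sum_{k\in\Lambda}\Theta_{ik}\,\rho(\nabla_kg)\leq(\Theta v)_i\,.
\]
Returning to~\eqref{eq-split}, we find that $T^m$ has gradient matrix $A'$ and response matrix $\Theta+A'$ with
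\[
A'=A^m+C\sum_{r\geq s}I_{2\tau}A^r+C_s\sqrt{\epsilon_{m-s}}\;I_{2s\tau}\,.
\]
Here $C$ does not depend on $s$ or $m$, and $C_s$ does not depend on $m$. Choosing first $s$ and then $m$ large makes $\|A'\|_w\leq\eta$.
\end{proof}

\subsection{Raising the couplings: Proof of Proposition~\ref{prop-R}}
For $J'\leq J''$ and $\delta_e=J''_e-J'_e$, let $\Delta$ be the symmetric matrix given by $(\Delta a)_u=\sum_{v\sim u}\delta_{uv}(a_u+a_v)$. Then
\begin{equation}\label{eq-Delta}
\|\Delta\|_w\leq(d+\bar K)\max_e\delta_e\,.
\end{equation}
Let $B_0=B_0(d,K)$ be an upper bound for $\|\zeta(z)\|_\infty$, valid for all lifts.

\begin{lemma}\label{lem-lift}
Suppose that a scheme $S$ for $J'$ has gradient matrix $A$ and response matrix $A''$, for fields up to $B+B_0$. Then its lift to $J''$ has gradient matrix $C_0(A+\Delta A'')$ for fields up to $B$, where $C_0\geq1$ depends only on $d$ and $K$.
\end{lemma}
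\begin{proof}
Let $\Phi(x,z)=S_{b+\zeta(z)}g(x)$. For a vertex $u$,
\[
\hat Sg(x^u)-\hat Sg(x)=\int\big(\Phi(x^u,z)-\Phi(x,z)\big)\,\lambda_{x^u}(dz)+\int\Phi(x,z)\,(\lambda_{x^u}-\lambda_x)(dz)\,.
\]
The product measures $\lambda_x$ and $\lambda_{x^u}$ differ only in the factors $e\ni u$. The densities of these factors are bounded above and below, and they differ by at most $C\alpha_e$. So the first integral is at most $C\int\nabla_u\Phi(x,z)\,\lambda_x(dz)$ in absolute value.

In the second integral we replace one factor at a time, using the bound $|\int\phi\,(p-p')|\leq\int|p-p'|\cdot\int|\phi'|$ for probability densities $p,p'$ on $[-1,1]$. Its absolute value is then at most
\[
C\sum_{e\ni u}\alpha_e\int|\partial_{z_e}\Phi(x,z)|\,\lambda_x(dz)=C\sum_{v\sim u}\alpha_{uv}^2\int(\partial_{b_u}+\partial_{b_v})S_{b+\zeta(z)}g(x)\,\lambda_x(dz)\,.
\]
Now apply the hypotheses and the bound $\alpha_e^2\leq C\delta_e$. Jensen's inequality gives $\int(S_{b+\zeta}(\nabla_kg)^2)^{1/2}d\lambda_x\leq(\hat S(\nabla_kg)^2)^{1/2}$, which completes the proof.
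\end{proof}

\begin{lemma}\label{lem-flat}
Let $J'$ be $L$-flat, and let $B,\eta>0$. There is a reversible scheme for $J'$, of length bounded in terms of $d,K,L,B,\eta$, which has a gradient matrix $A$ and a response matrix $\Theta+A$ with $\|A\|_w\leq\eta$, for fields up to $B$.
\end{lemma}
\begin{proof}
Choose an integer $M=M(d,K)$ so large that
\[
C_0\,(d+\bar K)\,\frac KM\,\big(\|\Theta\|_w+1\big)\leq\frac14\,.
\]
We show by induction on $j=0,\ldots,M$ that the assertion holds, for all $B$ and $\eta$, for the $L$-flat couplings $(j/M)J'$. By Lemma~\ref{lem-response}, it suffices to find for every $B$ a reversible scheme of bounded length with a gradient matrix of norm at most $\frac12$.

For $j=0$, the scheme $T$ of rule (a) satisfies $\nabla_iTg=e^{-1}T\nabla_ig$, so it has gradient matrix $e^{-1}I$. For $j\geq1$, take the scheme provided for $((j-1)/M)J'$ with field bound $B+B_0$ and with $\eta=1/(4C_0)$, and lift it to $(j/M)J'$. By Lemma~\ref{lem-lift} and~\eqref{eq-Delta}, the lift has a gradient matrix of norm at most $\frac14+\frac14$.
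\end{proof}

It remains to remove the flatness assumption. We do so by alternating between two families of cuts that are far from each other, as in the two-block arguments used on lattices (see, e.g.,~\cite{Cesi}). The role of the coordinate direction is played by $\log w$.

\begin{proof}[Proof of Proposition~\ref{prop-R}]
Define the \emph{height} of a vertex $v$ to be $\lfloor\log w_v/\log\bar K\rfloor$. Since $\Adj w\leq\bar Kw$, the heights of neighbors differ by at most $1$. Let $k$ be a large integer. Obtain $J^{(1)}$ from $J$ by setting to zero the coupling of every edge between heights $a-1$ and $a$ with $a\in2k\Z$. Obtain $J^{(2)}$ in the same way with $a\in k+2k\Z$. Each component of either model lies within $2k$ consecutive heights, so both are $\bar K^{2k}$-flat.

For $j=1,2$, apply Lemma~\ref{lem-flat} to $J^{(j)}$ with $B=K+B_0$ and some $\eta\leq1$, and let $R_j$ be the lift of the resulting scheme to $J$. Let $\Delta_j$ be the matrix associated with this lift. By Lemma~\ref{lem-lift} and~\eqref{eq-Delta}, the scheme $R=R_1R_2$ has, for fields up to $K$, a gradient matrix
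\[
A=C_0^2\,\Delta_1\Theta\Delta_2\Theta+A'\qquad\text{with}\qquad\|A'\|_w\leq C\eta\,,
\]
where $C$ does not depend on $k$. The matrices $\Delta_1$ and $\Delta_2$ are supported on sets of vertices at distance at least $k-1$ from each other. So $\|\Delta_1\Theta\Delta_2\|_w\leq Ce^{-ck}$ by Lemma~\ref{lem-static}. We may therefore choose $k$ and $\eta$, depending only on $d$ and $K$, so that $\|A\|_w\leq\frac12$. Then $A$ has norm at most $\frac12$ on $\ell^2$, and for increasing $g$,
\[
\sum_i\big(\nabla_iRg(x)\big)^2\leq\frac14\,R\Big(\sum_i(\nabla_ig)^2\Big)(x)\leq\frac14\Lip(g)^2\,.\qedhere
\]
\end{proof}

\section{Examples and remaining questions}\label{sec:examples}

\subsection{Proof of Corollary~\ref{cor-main}}
In each case it suffices to bound $\|\Sigma\|$. Put $\theta=\tanh\beta$. By Fisher's inequality~\cite{Fisher}, $\Sigma_{uv}$ is at most the sum of $\theta^{|\gamma|}$ over the self-avoiding paths $\gamma$ from $u$ to $v$.

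In case~\eqref{it-uniq}, the row sums of $\Sigma$ are at most $1+\sum_{m\geq1}d(d-1)^{m-1}\theta^m<\infty$.

In case~\eqref{it-tree} we may assume that $d\geq2$. Root each tree at a leaf, and give a vertex at depth $m$ the weight $a_v=(d-1)^{-m/2}$. A path from $u$ takes some number $i$ of steps toward the root and then some number $j$ of steps away from it, and there are at most $(d-1)^j$ such paths. Hence
\[
\sum_v\Sigma_{uv}\frac{a_v}{a_u}\leq\sum_{i,j\geq0}\big(\theta\sqrt{d-1}\big)^{i+j}=\big(1-\theta\sqrt{d-1}\big)^{-2}\,,
\]
and Schur's test applies.

In case~\eqref{it-rho}, $\Sigma\leq\sum_m(\theta\Adj)^m$ entrywise, so $\|\Sigma\|\leq(1-\theta\varrho)^{-1}$. A planar graph has an orientation with out-degrees at most $5$. The adjacency matrix of this orientation has norm at most $\sqrt{5d}$, whence $\varrho\leq2\sqrt{5d}$. The adjacency operator of the product of the $k$-regular tree with $\Z^m$ has norm $2\sqrt{k-1}+2m$, which bounds $\varrho$ for every finite subgraph. \qed

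\subsection{Remaining questions}
The full conclusion of~\cite{LS} under the hypothesis of Theorem~\ref{thm-main} would be cutoff from the worst initial state, with an $O(1)$-window around the time at which the squared magnetizations sum to $1$ (in zero field). We have not proved this. Every comparison in \S\ref{sec:cutoff} requires the law of the chain to have a monotone density, which fails for a general initial state. Worst-case cutoff would follow from Theorem~\ref{thm-main} if one could show that no initial state is slower than both extreme states by more than $o(\log n)$.

Our constants also grow very rapidly with $d$ and $K$, because of the nested schemes. So the argument does not reach the general product condition, in which the relaxation time may diverge as long as it is of smaller order than the mixing time.

\end{document}
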